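\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\sO}{{\mathcal O}}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Curves on generic surfaces]{The least genus of a curve on a generic surface in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove in every characteristic that the least geometric genus of a curve on a generic surface of degree $d\ge 5$ in $\PP^3$ is $\binom{d-1}{2}-3$. Over the complex numbers this is Xu's theorem, conjectured by Harris. We also prove that the least genus of a multisection not killed by $2$ on a generic elliptic surface of height $d\ge 3$ is $d-2$. This sharpens a theorem of Ulmer and extends it to every characteristic.
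\end{abstract}
\maketitle

\section{Introduction}

On a very general complex surface of degree $d\ge5$ in $\PP^3$, a section by a tritangent plane has geometric genus $\binom{d-1}{2}-3$. Harris conjectured that no curve on the surface has smaller genus. After work of Clemens \cite{Clemens}, this was proved by Xu \cite{Xu} (see also \cite{Ein}, \cite{Voisin} and \cite{CR}). The proofs differentiate the curve with respect to the coefficients of the equation of the surface. For elliptic surfaces, Ulmer \cite{Ulmer} showed that on a very general complex Jacobian elliptic surface over $\PP^1$ with $p_g\ge2$, every rational curve is the zero section or lies in a fiber.

In characteristic $p>0$, the curve and its normalization may be defined only over an inseparable extension of the field of coefficients, and then one cannot differentiate. Inseparable families of curves do behave badly. Fermat surfaces of arbitrarily large degree can be unirational \cite{Shioda}, and so are all supersingular $K3$ surfaces of Artin invariant at most $9$ \cite{Zou}. Riedl and Woolf \cite{RW} proved that a very general surface of degree $d\ge5$ still has no rational curve, and Smith \cite{Smith} gave a lower bound, linear in $d$, for its covering gonality. To our knowledge, the statements of Xu and of Ulmer have both remained open in positive characteristic.

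We settle both. Throughout, $K$ is an algebraically closed field of characteristic $p\ge0$. An equation over $K$ is called \emph{generic} if its coefficients are algebraically independent over the prime field. When $K$ is uncountable, a very general equation is generic. The first theorem bounds the genus of a curve from below by the dimension of the linear span of its image under the canonical map of the surface.

\begin{thm}\label{thm1}
Let $X\subset\PP^3_K$ be a generic surface of degree $d\ge5$, and let $C\subset X$ be an integral curve of geometric genus $g$. Let $\rho$ be the rank of the restriction map
\[H^0(\PP^3_K,\sO(d-4))\to H^0(C,\sO(d-4)).\]
Then $g\ge\rho-1$.
\end{thm}

\begin{cor}\label{cor1}
The least geometric genus of an integral curve on $X$ is $\binom{d-1}{2}-3$. A curve which is not a plane section has geometric genus at least $(d-2)(d-4)$. A curve of degree greater than $d(d-4)$ has geometric genus at least $\binom{d-1}{3}-1$.
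\end{cor}

We state the result on elliptic surfaces in terms of the generic fiber. A finite extension of $K(t)$, separable or not, is the function field of a smooth projective curve over $K$, and its genus is the genus of that curve.

\begin{thm}\label{thm2}
Let $d\ge3$, and let $E$ be the elliptic curve
\[y^2+a_1xy+a_3y=x^3+a_2x^2+a_4x+a_6\]
over $K(t)$, where $a_i\in K[t]$ has degree $id$, and the coefficients of all the $a_i$ are algebraically independent over the prime field. Let $L$ be a finite extension of $K(t)$ such that $E(L)$ contains a point $Q$ with $2Q\ne0$. Then the genus of $L$ is at least $d-2$, and this bound is attained.
\end{thm}

Here $p_g=d-1$, so Ulmer's theorem is the case $K=\C$, $L\cong\C(u)$ of the next corollary. In characteristic $2$ his statement has exactly one exception.

\begin{cor}\label{cor2}
Let $L$ be a finite extension of $K(t)$ of genus less than $d-2$. Then $E(L)=0$, unless $p=2$ and $\sqrt t\in L$, in which case $E(L)\cong\Z/2\Z$.
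\end{cor}

The proofs do not differentiate the curve. We write the surface as a hypersurface in $\Gm^3$, and vary only the coefficients in the interior of the Newton polytope. The curve then moves in a family which meets the toric boundary along fixed curves. We show that such a family, if it covers the torus, depends on at most $g+1$ parameters. The part of a volume form is played by the symbol $\{x_1,x_2,x_3\}$ in Milnor $K$-theory with rational coefficients, which survives inseparable extensions.

Several ingredients have a history. The use of a top degree class against rational equivalence of $0$-cycles is due to Mumford \cite{Mumford}, and, in a form valid in all characteristics, to Bloch \cite[Lecture~1]{Bloch}. For a torus of dimension $2$, our bound on the number of parameters is a form of Zariski's bound for Severi varieties, which Tyomkin \cite{Tyomkin} proved in positive characteristic by tropical methods. Varying an equation by the multiples of a fixed form, and then varying that form, is familiar from the infinitesimal arguments of \cite{Clemens}, \cite{Ein} and \cite{Xu}.

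\section{Some preliminaries on generic points and symbols}

We fix an algebraically closed field $\Omega\supset K$ of infinite transcendence degree over $K$. For a subfield $k\subset\Omega$ and a family $u$ of elements of $\Omega$, we write $\td(u/k)$ for the transcendence degree of $k(u)$ over $k$.

In this section and the next two, $C$ is a smooth connected projective curve of genus $g$ over $K$. Points $P_1,\dots,P_s\in C(\Omega)$ are called \emph{independent} if they generate a field of transcendence degree $s$ over $K$. Any two independent $s$-tuples generate $K$-isomorphic fields, since $C^s$ is integral. Independent points impose the largest possible number of conditions on a finite dimensional space of sections of a line bundle defined over $K$. Indeed, $P_j$ is not a zero of any nonzero section defined over $K(P_1,\dots,P_{j-1})$.

\begin{lem}\label{pencil}
Let $P_0,\dots,P_g$ be independent. There are $R_0,\dots,R_g\in C(\Omega)$ such that
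\begin{itemize}
\item[(i)] $R_0+\dots+R_g$ is linearly equivalent to $P_0+\dots+P_g$,
\item[(ii)] $P_0,R_0,\dots,R_g$ are independent,
\item[(iii)] $P_1,\dots,P_g$ are algebraic over $K(P_0,R_0,\dots,R_g)$.
\end{itemize}
\end{lem}

\begin{proof}
Any $g$ of the $P_j$ impose independent conditions on $H^0(C,\omega_C)$, so their sum has $h^0=1$. By Riemann--Roch there is a nonconstant function $\varphi$, defined over $K'=K(P_0,\dots,P_g)$, with poles bounded by $P_0+\dots+P_g$. By the first remark this divisor is exactly its divisor of poles. Choose $\lambda\in\Omega$ transcendental over $K'$, and let $R_0+\dots+R_g$ be the divisor of zeros of $\varphi-\lambda$. This gives (i).

Let $\Lambda$ be the algebraic closure of $K(P_0,R_0,\dots,R_g)$. The linear system $|R_0+\dots+R_g-P_0|$ is defined over $\Lambda$, and its only member is $P_1+\dots+P_g$. This gives (iii). Hence $\Lambda$ contains $K'$ and $\lambda=\varphi(R_0)$, so $\td(\Lambda/K)\ge g+2$, which is (ii).
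\end{proof}

We use Rado's theorem on independent transversals \cite{Rado} in the following form.

\begin{lem}[Rado]\label{rado}
Let $k\subset\Omega$ be a subfield, and let $A_1,\dots,A_g$ be finite subsets of $\Omega$. Suppose that $\td(\bigcup_{j\in J}A_j/k)\ge|J|$ for all $J\subset\{1,\dots,g\}$. Then there are $y_j\in A_j$ such that $y_1,\dots,y_g$ are algebraically independent over $k$.
\end{lem}

Next we recall two facts on Milnor $K$-theory \cite[\S\S7.1, 7.4]{GS}. Modulo $2$-torsion, a symbol is multilinear and alternating in its entries. For $c\in C(\Omega)$ there is a residue map $\partial_c:K^M_{n+1}(\Omega(C))\to K^M_n(\Omega)$ with
\[\partial_c\{f,u_1,\dots,u_n\}=\ord_c(f)\,\{u_1(c),\dots,u_n(c)\}\]
whenever the $u_i$ are units at $c$, and one has the reciprocity law
\begin{equation}\label{recip}
\sum_{c\in C(\Omega)}\partial_c=0.
\end{equation}
Symbols are detected by valuations in the usual way.

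\begin{lem}\label{symbol}
Let $\xi_1,\dots,\xi_n\in\Omega$ be algebraically independent over a subfield $k$. There is a homomorphism $\nu:K^M_n(\Omega)\to\Q$ with $\nu\{\xi_1,\dots,\xi_n\}=1$ which vanishes on every symbol whose entries are algebraically dependent over $k$.
\end{lem}

\begin{proof}
Give $\Z^n$ the lexicographic order. Let $v$ be the monomial valuation of $k(\xi_1,\dots,\xi_n)$ which is trivial on $k$ and sends the $\xi_i$ to the standard basis. Extend $v$ to $\Omega$, and extend the inclusion $\Z^n\subset\Q^n$ to a homomorphism $\pi:v(\Omega^\times)\to\Q^n$. The function
\[\nu(\alpha_1,\dots,\alpha_n)=\det\big(\pi v(\alpha_1),\dots,\pi v(\alpha_n)\big)\]
is multilinear. If it is nonzero, distinct monomials in the $\alpha_i$ have distinct values, so the $\alpha_i$ are algebraically independent over $k$. In particular $\nu$ vanishes when two entries have sum $1$, so it factors through $K_n^M(\Omega)$.
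\end{proof}

\section{Using the reciprocity law}

Let $k\subset K$ be an algebraically closed subfield, and let $n\ge2$. Let $x=(x_1,\dots,x_n)$ be a tuple of nonzero rational functions on $C$, not all constant. For independent points $P_1,\dots,P_s$, put
\[\psi(s)=\td\big(x(P_1),\dots,x(P_s)/k\big).\]
For large $s$, one should think of $\psi(s)-s$ as the number of parameters over $k$ on which the image of $C$ in $\Gm^n$ depends.

\begin{prop}\label{key}
Assume that $N=\td(K/k)$ is finite, and that
\begin{itemize}
\item[(a)] $x_1,\dots,x_n$ are algebraically independent over $k$,
\item[(b)] if $c\in C(K)$ is a zero or a pole of some $x_i$, then the values at $c$ of those monomials $x^m$, $m\in\Z^n$, which are units at $c$ have transcendence degree at most $n-2$ over $k$.
\end{itemize}
Then $\psi(s)-s\le g+n-2$ for all $s$.
\end{prop}

\begin{proof}
We suppose that the inequality fails for some $s$. We may assume that $x_1$ is not constant, so that a point $P\in C(\Omega)\setminus C(K)$ is algebraic over $K(x_1(P))$.

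\smallskip
\noindent{\sf Step 1:} \emph{One has $\psi(r)\ge n+2(r-1)$ for $1\le r\le g+1$.}

The increment
\[\psi(j)-\psi(j-1)=\td\big(x(P_j)/k(x(P_1),\dots,x(P_{j-1}))\big)\]
is at least $1$. By symmetry of the points, it does not increase with $j$. By (a), $\psi(1)=n$. So if $\psi(r)<n+2(r-1)$, the increments are equal to $1$ from $j=r$ on. Then for all $s$,
\[\psi(s)-s\le\psi(r)-r\le n+r-3\le g+n-2,\]
against our supposition.

\smallskip
Now take $P_0,\dots,P_g$ and $R_0,\dots,R_g$ as in Lemma~\ref{pencil}. None of these points is defined over $K$, so the $x_i$ are units at all of them.

\smallskip
\noindent{\sf Step 2:} \emph{There is a field $k_2\supset k$ over which the coordinates of $x(P_0)$ are algebraically independent, and which contains a coordinate of each of $x(P_1),\dots,x(P_g)$ and of each of $x(R_0),\dots,x(R_g)$.}

Let $\Lambda$ be the algebraic closure of $K(P_0,R_0,\dots,R_g)$, and put
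\[k_1=k\big(x_1(R_0),\dots,x_1(R_g)\big).\]
By Lemma~\ref{pencil}(ii), $\td(\Lambda/k)=N+g+2$ and $\td(k_1/k)=g+1$. Thus $\td(\Lambda/k_1)=N+1$.

Let $J\subset\{1,\dots,g\}$ and $r=|J|+1$. Let $u$ be the family of all coordinates of the $x(P_j)$ for $j\in J\cup\{0\}$. It lies in $\Lambda$ by Lemma~\ref{pencil}(iii). The field $\Lambda$ is algebraic over the compositum of $K$ and $k_1(u)$, since this compositum contains $x_1(P_0)$ and all the $x_1(R_j)$. Hence
\[\td(\Lambda/k_1(u))=\td(K/k_1(u))\le\td(K/k(u))=N+r-\psi(r),\]
where the last equality holds because $\td(u/K)=r$. Using Step 1, we get
\[\td(u/k_1)\ge\psi(r)-r+1\ge n+|J|.\]
For $J=\emptyset$, this says that the coordinates of $x(P_0)$ are algebraically independent over $k_1$. For general $J$, it then gives the hypothesis of Lemma~\ref{rado} over the field $k_1(x(P_0))$, with $A_j$ the set of coordinates of $x(P_j)$. We obtain coordinates $y_j$ of $x(P_j)$, for $1\le j\le g$, which are algebraically independent over $k_1(x(P_0))$. The field $k_2=k_1(y_1,\dots,y_g)$ has the required properties.

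\smallskip
\noindent{\sf Step 3:} \emph{The contradiction.}

Let $\nu$ be given by Lemma~\ref{symbol} for the field $k_2$ and the tuple $x(P_0)$. Let $f\in\Omega(C)$ have divisor $\sum R_j-\sum P_j$. We apply \eqref{recip} to $\sigma=\{f,x_1,\dots,x_n\}$, and then apply $\nu$. By Step 2, the points at which all the $x_i$ are units contribute
\[\sum_{j=0}^g\nu\{x(R_j)\}-\sum_{j=0}^g\nu\{x(P_j)\}=-1.\]
Let $c$ be any other point. It is defined over $K$, so $f$ is a unit at $c$. Choose a basis $u_1,\dots,u_n$ of the group of monomials in $x$ such that $u_2,\dots,u_n$ are units at $c$. Modulo $2$-torsion we have $\sigma=\pm\{u_1,f,u_2,\dots,u_n\}$, so
\[\nu(\partial_c\sigma)=\pm\ord_c(u_1)\,\nu\{f(c),u_2(c),\dots,u_n(c)\}.\]
This is $0$, since $u_2(c),\dots,u_n(c)$ are algebraically dependent over $k$ by (b). So \eqref{recip} gives $-1=0$.
\end{proof}

We apply this to curves on a hypersurface of the torus.

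\begin{prop}\label{toric}
Let $F=\sum_m b_mX^m$ be a nonzero Laurent polynomial in $n\ge 2$ variables over $K$. Let $I$ be the set of lattice points in the interior of its Newton polytope in $\R^n$. Assume that $b_m\in k$ for $m\notin I$, and put
\[\kappa=|I|-\td\big((b_m)_{m\in I}/k\big).\]
Suppose that $F(x)=0$, and that $x_1,\dots,x_n$ are algebraically independent over $k$. Let $\rho$ be the dimension of the $K$-span of the functions $x^m$, $m\in I$. Then
\[g\ge\rho-\kappa-n+2.\]
\end{prop}

\begin{proof}
All the data are defined over an algebraically closed field of finite transcendence degree over $k$, so we may assume that $\td(K/k)$ is finite. We check (b). If $c$ is a zero or a pole of some $x_i$, the linear form $m\mapsto\ord_c(x^m)$ is nonzero. The exponents of $F$ at which it is minimal are therefore not in $I$. Let $m_0$ be one of them. Evaluating $x^{-m_0}F(x)=0$ at $c$ gives a nonzero Laurent polynomial over $k$ which vanishes at $u_2(c),\dots,u_n(c)$, in the notation of Step 3. Thus (b) holds.

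Take independent points $P_1,\dots,P_\rho$, and let $u$ be the family of coordinates of the $x(P_j)$. The matrix $(x^m(P_j))_{m\in I,\,j\le\rho}$ has rank $\rho$. So the equations
\[\sum_{m\in I}b_mx^m(P_j)=-\sum_{m\notin I}b_mx^m(P_j),\qquad 1\le j\le\rho,\]
are $\rho$ independent linear conditions over $k(u)$ on $b=(b_m)_{m\in I}$. Hence $\td(b/k(u))\le|I|-\rho$. On the other hand $\td(b,u/k)\ge|I|-\kappa+\rho$, since $\td(u/K)=\rho$. It follows that $\psi(\rho)\ge2\rho-\kappa$, and Proposition~\ref{key} gives the result.
\end{proof}

\section{A reduction step common to Theorems \ref{thm1} and \ref{thm2}}\label{s:red}

Let $k_0\subset K$ be the algebraic closure of the prime field. Let $S=k_0[z_0,\dots,z_3]$ be graded by positive weights $w_0=1,w_1,w_2,w_3$, and let $W={\rm Proj}\,S$. Let $D$ be a common multiple of the $w_i$ such that $e=D-\sum w_i$ is positive. The universal hypersurface
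\[\sX=\{(F,P)\in S_D\times W : F(P)=0\}\]
is a vector bundle over $W$, so it is irreducible of dimension $\dim S_D+2$.

A \emph{frame} is a system $z'_0,\dots,z'_3$ of homogeneous generators of $S$, of degrees $w_0,\dots,w_3$. We write $G=z'_0z'_1z'_2z'_3$ for its product. Frames form a dense open subset of $\prod S_{w_i}$. This subset is the connected algebraic group $\Gamma$ of graded automorphisms of $S$, which acts on $\sX$.

Let $F\in S_D\otimes K$ be generic, and let $\iota:C\to W_K$ be a nonconstant morphism with image in $\{F=0\}$. Let $\rho$ be the codimension in $S_e\otimes K$ of the space of forms vanishing on $\iota(C)$. Let $P$ be the generic point of $C$, and let $Z\subset\sX$ be the closure over $k_0$ of $(F,\iota(P))$. It is irreducible, it dominates $S_D$, and its codimension in $\sX$ is at most $1$.

We enlarge $K$, and translate $F$ and $\iota$ by a point of $\Gamma$ which is generic over the original field. Then $F$ remains generic, $g$ and $\rho$ are unchanged, and $Z$ is replaced by the closure of $\Gamma\cdot Z$. Thus \emph{we may assume that $Z$ is stable under $\Gamma$}.

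\begin{prop}\label{alt}
At least one of the following holds.
\begin{itemize}
\item[(i)] $g\ge\rho-1$.
\item[(ii)] $Z$ is a divisor in $\sX$. Moreover, if $(F_1,P_1)\in Z(k_0)$, if $G$ is the product of a frame with $G(P_1)\ne0$, and if $h\in S_e$ vanishes at $P_1$, then $(F_1+Gh,P_1)\in Z(k_0)$.
\end{itemize}
\end{prop}

\begin{proof}
For a frame with product $G$, the open set $W_G=\{G\ne0\}$ is a torus, with coordinates $X_i=z'_i/(z'_0)^{w_i}$ for $1\le i\le3$. Let $\sX_G$ be its preimage in $\sX$. As $(z'_0)^e\in S_e$ has no zero on $W_G$, the projection
\[q_G:\sX_G\to(S_D/GS_e)\times W_G\]
is a torsor under the vector bundle whose fiber at $P_1$ is $\{Gh: h\in S_e,\ h(P_1)=0\}$.

Suppose that $q_G(Z\cap\sX_G)$ is dense for some frame. Write $F/(z'_0)^D$ as a polynomial in the $X_i$. Its coefficients are algebraically independent over $k_0$. Its Newton polytope is a simplex, whose interior lattice points correspond to the monomials divisible by $G$. Let $k$ be the algebraic closure of the field generated by the other coefficients. The density of the image means that the functions $x_i=\iota^*X_i$ are algebraically independent over $k$. The interior monomials span $GS_e/(z'_0)^D$, so their span on $C$ has dimension $\rho$. Proposition~\ref{toric}, with $n=3$ and $\kappa=0$, gives (i).

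Suppose that the image is dense for no frame. Then $Z\ne\sX$, so $Z$ is a divisor. If $Z\cap\sX_G$ is not empty, let $B$ be the closure of its image. Then $q_G^{-1}(B)$ is an irreducible proper closed subset of $\sX_G$ containing the divisor $Z\cap\sX_G$. The two are therefore equal, and this gives (ii).
\end{proof}

\section{The case of a surface in $\PP^3$}

\begin{proof}[Proof of Theorem~\ref{thm1}]
We apply Section~\ref{s:red} to the normalization of the curve, with all weights equal to $1$, $D=d$ and $e=d-4$. We have to exclude (ii) in Proposition~\ref{alt}.

Let $P_1\in\PP^3(k_0)$. Since $\Gamma$ is transitive on $\PP^3$, the fiber of $Z$ over $P_1$ is not empty. Under (ii), it is stable under translation by the linear span of the forms $Gh$. The frames with $G(P_1)\ne0$ are dense in $S_1^4$, so their products span $S_4$. The ideal of $P_1$ is generated by linear forms, and $e\ge1$. Hence the $Gh$ span the whole space of forms of degree $d$ vanishing at $P_1$. So $Z$ contains every fiber of $\sX\to\PP^3$, and is not a divisor.
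\end{proof}

\begin{proof}[Proof of the lower bounds in Corollary~\ref{cor1}]
By the Noether--Lefschetz theorem, proved in all characteristics by Deligne \cite{Deligne}, ${\rm Pic}(X)$ is generated by $\sO_X(1)$. So $C$ is cut out on $X$ by a form of some degree $m\ge1$.

\smallskip
\noindent{\sf Case 1:} $m\ge2$.

Then $\rho=\binom{d-1}{3}-\binom{d-1-m}{3}$, where the second term is read as $0$ if $m>d-4$. This is at least its value for $m=2$, which is $(d-3)^2$. Theorem~\ref{thm1} gives the last two assertions of the corollary. Moreover
\[(d-2)(d-4)-\Big(\binom{d-1}{2}-3\Big)=\frac{(d-4)(d-5)}{2}\ge0.\]

\smallskip
\noindent{\sf Case 2:} $m=1$, \emph{so that $C=X\cap\Pi$ for a plane $\Pi$.}

The plane is defined over an algebraically closed field $k_1$ with $\td(k_1/k_0)\le3$. Choose coordinates $z_0,z_1,z_2$ on $\Pi$, defined over $k_1$, such that no coordinate point lies on $C$. Let $F$ be the equation of $X$. The transcendence degree over $k_1$ of the coefficients of $F$ falls short of their number by at most $3$. The same is then true of $F|_\Pi$, since restriction to $\Pi$ is a surjective linear map defined over $k_1$.

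The Newton polygon of $F|_\Pi$ is the full triangle, with $|I|=\binom{d-1}{2}$ interior points. Let $k$ be the algebraic closure of the field generated over $k_1$ by the boundary coefficients. In the notation of Proposition~\ref{toric} we have $\kappa\le3$. We also have $\rho=|I|$, since $C$ is integral of degree $d$.

If the two affine coordinates were algebraically dependent over $k$ on $C$, then $C$ would be defined over $k$. The coefficient of $z_0^d$ in $F|_\Pi$ is nonzero and lies in $k$, so all the coefficients would lie in $k$. This is impossible, because $|I|>3$. Proposition~\ref{toric} with $n=2$ now gives $g\ge\binom{d-1}{2}-3$.
\end{proof}

We show in Section~\ref{ss:sharp} that this value is attained.

\section{The case of an elliptic surface}

Here (ii) of Proposition~\ref{alt} does occur, for instance for torsion multisections. We treat it by specialization, using the following standard fact.

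\begin{lem}\label{special}
Let $Z\to V$ be a dominant projective morphism of irreducible varieties over $k_0$. Suppose that the components of the geometric generic fiber are curves of geometric genus at most $g$. Then every one-dimensional irreducible component $Y$ of a closed fiber has geometric genus at most $g$.
\end{lem}

\begin{proof}
The hypothesis holds for all geometric fibers over a dense open set $V'\subset V$. Take a point $z\in Y$ on no other component of its fiber, and a smooth connected curve $B\to Z$ which passes through $z$ and meets the preimage of $V'$. Let $\Sigma$ be an irreducible component of $Z\times_VB$ containing the tautological section. It is a surface dominating $B$, so its fiber through $z$ has pure dimension $1$, and contains $Y$. By semistable reduction, after a finite base change $\Sigma$ is the image of an iterated blow-up of a regular semistable family of curves of genus at most $g$. So $Y$ is dominated by a curve of genus at most $g$.
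\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm2}]
Take $S=k_0[s,t,x,y]$ with weights $1,1,2d,3d$, and $D=6d$. Then $e=d-2$. We homogenize the Weierstrass equation with respect to $s$, enlarge $K$, and rescale $x$ and $y$ by two new transcendentals. The result is a generic form $F$ of degree $D$. Let $C$ be the curve with function field $L$, and let $\iota$ be given by $Q$. The space $S_e$ consists of the forms of degree $d-2$ in $s,t$, and $t/s$ is not constant on $C$. So $\rho=d-1$, and (i) of Proposition~\ref{alt} is the desired bound. We assume (ii), and prove that $g\ge d-1$.

Call a point $(F_1,P_1)$ of $\sX$ \emph{regular} if $P_1=(1,\tau,x_1,y_1)$, the coefficients of $y^2$ and $x^3$ in $F_1$ are nonzero, and the cubic $F_1(1,\tau,x,y)=0$ is smooth. A regular point determines an elliptic curve $E_1$, with origin at infinity, and a point $Q_1=(x_1,y_1)$ on it. Elements of $\Gamma$ act by linear substitutions in $s,t$ and by changes of Weierstrass coordinates. So the generic point of $Z$ is regular, and satisfies $2Q_1\ne0$ and $j(E_1)\ne0$.

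\smallskip
\noindent{\sf Step 1:} \emph{Whether a regular $k_0$-point lies in $Z$ depends only on the isomorphism class of $(E_1,Q_1)$.}

Let $(F_1,P_1)$ and $(F_2,P_2)$ give isomorphic pairs. The group $\Gamma$ contains the translations of $t/s$ and the constant changes of Weierstrass coordinates. It also contains the weighted homotheties, which fix $W$ and multiply a form by any nonzero scalar. As $Z$ is stable under $\Gamma$, we may assume that $P_1=P_2$, that $\tau=0$, and that $F_1(1,0,x,y)=F_2(1,0,x,y)$. Then $F_2-F_1\in tS_{6d-1}$.

The frames with $G(P_1)\ne0$ are dense, so their products span $S_2S_{2d}S_{3d}$. Every $h\in tS_{d-3}$ vanishes at $P_1$. Finally $S_2S_{2d}S_{3d}S_{d-3}$ spans $S_{6d-1}$, because a monomial of degree $6d-1$ is the product of one of $1,x,y,x^2,xy$ with a monomial in $s,t$. So $F_2-F_1$ is a sum of forms $Gh$ as in (ii), and Step 1 follows.

\smallskip
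\noindent{\sf Step 2:} \emph{Some closed fiber of $Z\to S_D$ has a one-dimensional component of geometric genus $d-1$.}

The rational map $Z\dashrightarrow S_D\times\A^1$ given by $(F_1,\tau)$ is dominant. Since $Z$ is a divisor, it is generically finite. So we can choose a regular $k_0$-point of $Z$ with $2Q_1\ne0$ and $j(E_1)\ne0$, such that only finitely many points of the cubic $E_1$ lie in $Z$. As $j(E_1)\ne0$, we may write
\[E_1:\ Y^2+XY=X^3+\lambda,\qquad Q_1=(X_1,Y_1),\qquad 2Y_1+X_1\ne0,\]
with $\lambda\in k_0$. Indeed, this equation has $j$-invariant $-1/(\lambda+432\lambda^2)$.

Choose $\beta_1,\beta_2\in k_0[t]$, of degrees at most $d$ and $2d$, such that the curve
\[H:\ w^2+\beta_1w=\beta_2\]
has genus $d-1$. For $p\ne2$, take $\beta_1=0$ and $\beta_2$ squarefree of degree $2d$. For $p=2$, take $\beta_1=1$ and $\beta_2=t^{2d-1}$. Put $r=2w+\beta_1$ and $\delta=r^2=\beta_1^2+4\beta_2$. Let $F^*\in S_D$ be the homogenization of
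\[y^2+\beta_1xy-\beta_2x^2-x^3-\lambda\delta^3.\]
The substitution
\begin{equation}\label{twist}
x=r^2X,\qquad y=r^3Y+wr^2X
\end{equation}
turns this polynomial into $r^6(Y^2+XY-X^3-\lambda)$. So its fibers over $\{\delta\ne0\}$ are all isomorphic to $E_1$.

By Step 1, the fiber $Z_{F^*}$ has only finitely many points over each value of $t$ with $\delta\ne0$. Again by Step 1, it contains the image of $H\cap\{\delta\neq0\}$ under \eqref{twist} with $(X,Y)=(X_1,Y_1)$. The closure of this image is therefore a one-dimensional component of $Z_{F^*}$. On $H$, the function $y$ differs from its conjugate over $k_0(t)$ by $r^3(2Y_1+X_1)\ne0$. So the component is birational to $H$.

\smallskip
The components of the geometric generic fiber of $Z\to S_D$ are conjugate to one another, and one of them is $\iota(C)$. They thus have geometric genus at most $g$. Lemma~\ref{special} and Step 2 give $g\ge d-1$.
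\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor2}]
By Theorem~\ref{thm2}, $E(L)$ is killed by $2$.

Let $p\ne2$. After completing the square, the points of order $2$ are given by a monic cubic in $x$ whose other coefficients are generic polynomials of degrees $2d$, $4d$ and $6d$. It defines a complete curve in the total space of $\sO_{\PP^1}(2d)$. A singularity at a given point imposes three independent conditions on such a cubic, so the generic curve is smooth. It is irreducible, since two components would meet. By adjunction its genus is $6d-2$, so its function field does not embed in $L$.

Let $p=2$. The only point of order $2$ is given by $x=a_3/a_1$ and $y^2=x^3+a_2x^2+a_4x+a_6$. As $a_6$ is generic, the right hand side has nonzero derivative with respect to $t$. So the field of definition of this point is $K(\sqrt t)$.
\end{proof}

\section{Further remarks}

\subsection{The bounds are attained}\label{ss:sharp}

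In $\PP^3$, consider the surface $z_0z_1z_2A+z_3B=0$, where $A$ and $B$ are forms of degrees $d-3$ and $d-1$ which do not vanish at the three coordinate points of the plane $z_3=0$. Its section by this plane has ordinary nodes at these points.

The requirement that a plane section be singular at three given points consists of nine equations, in the three parameters of the plane and the six parameters of the points. At our example their Jacobian matrix is block triangular. Three of the diagonal blocks are the Hessians of the nodes, which are invertible in every characteristic. The last is, up to the nonzero values of $B$, the evaluation of linear forms at three non-collinear points. So the scheme of solutions is \'etale over the space of surfaces at this point.

Hence the generic surface has a plane section with three singular points. This section is integral by the Noether--Lefschetz theorem, and its geometric genus is at most $\binom{d-1}{2}-3$. This completes the proof of Corollary~\ref{cor1}.

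For elliptic surfaces, take $a_1,a_2,a_4$ of degrees at most $d,2d,4d$, and polynomials $\xi,\eta,A,B_1,B_2$ of degrees at most $2d$, $3d$, $2d+1$, $d-1$, $2d-2$. Put
\begin{align*}
a_3&=AB_1-2\eta-a_1\xi,\\
a_6&=A^2B_2+\eta^2+a_1\xi\eta+a_3\eta-\xi^3-a_2\xi^2-a_4\xi.
\end{align*}
If $w^2+B_1w=B_2$, then $Q=(\xi,\eta+Aw)$ satisfies the Weierstrass equation, and $K(t,w)$ has genus at most $d-2$. At $Q$ we have $2y+a_1x+a_3=A(2w+B_1)$. So $2Q\ne0$ as soon as $A(B_1^2+4B_2)\ne0$.

It remains to see that the map from these parameters to $(a_1,a_2,a_3,a_4,a_6)$ is dominant. At the point $a_1=a_2=\xi=\eta=B_2=0$, $a_4=B_1=1$, $A=t^{2d+1}$, its differential is given by
\[\dot a_3=\dot A+A\dot B_1-2\dot\eta,\qquad \dot a_6=A^2\dot B_2+A\dot\eta-\dot\xi.\]
It is surjective in every characteristic: one solves first for $\dot a_6$ and then for $\dot a_3$, by division by $A$. This completes the proof of Theorem~\ref{thm2}.

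\subsection{Genus and degree}

Over $\C$, the genus of a curve on a very general surface of degree $d\ge5$ is bounded below by a positive multiple of the degree of the curve (\cite{Clemens}, \cite{CR}). We do not prove this in positive characteristic. The bound of Theorem~\ref{thm1} grows with the degree of $C$ only until it reaches $p_g(X)-1$, since only $p_g(X)$ coefficients are varied in its proof.

\end{document}
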